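\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title{Finite volume manifolds with many hyperbolic planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\B}{\mathcal B}
\newcommand{\J}{\mathcal J}
\newcommand{\N}{\mathcal N}
\newcommand{\V}{\mathcal V}
\newcommand{\n}{\nabla}
\newcommand{\w}{\omega}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\II}{\mathrm{II}}
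\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{im}

\begin{document}

\begin{abstract}
A Riemannian manifold has \emph{many hyperbolic planes} if each of its geodesics lies in an immersed totally geodesic surface of curvature $-1$. Lin and Schmidt conjectured that a complete finite volume manifold of this kind is locally symmetric.

We prove the conjecture under the weaker hypothesis that each geodesic carries a non-zero normal Jacobi field with $J''=J$. This is a hyperbolic rank-rigidity theorem in all dimensions with no assumption on the sign or size of the curvature.
\end{abstract}

\maketitle

\section{\bf Introduction}

Consider the following two conditions on a complete, connected, smooth Riemannian manifold $M$.

\begin{enumerate}
\item[(P)] Each geodesic lies in an immersed totally geodesic surface of curvature $-1$.
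\item[(J)] Along each unit speed geodesic $\gamma:\R\to M$ there is a non-zero normal Jacobi field $J$ with $R(J,\dot\gamma)\dot\gamma=-J$.
\end{enumerate}

Condition (P) implies (J), and both hold in suitably scaled locally symmetric spaces of negative curvature. If $-1$ is an extremal curvature, that is, if $\sec\le-1$ or $\sec\ge-1$, then (J) says that $M$ has positive hyperbolic rank in the sense of \cite{scwo}.

Rank-rigidity began with the theorem of Ballmann and Burns--Spatzier in non-positive curvature \cite{ba,busp}. Hamenst\"adt proved that compact manifolds with $\sec\le -1$ and positive hyperbolic rank are locally symmetric \cite{ha}. The same conclusion was reached by Constantine for compact non-positively curved manifolds of Euclidean rank one which are odd dimensional or strongly pinched \cite{co}, and by Connell, Nguyen and Spatzier for compact manifolds with $-1\le\sec\le-\frac14$ \cite{cns}. In dimension three, Schmidt and Wolfson treated finite volume manifolds with extremal curvature $-1$ \cite{scwo}, and Lin removed the curvature bound \cite{li}. Lin and Schmidt then found inhomogeneous manifolds of infinite volume satisfying (P) in every dimension $n\geq 3$, and conjectured that the finite volume examples are all locally symmetric \cite{lisc}. We prove:

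\begin{thm}\label{mainJ}
Let $M$ be a complete finite volume manifold satisfying \textup{(J)}. Then the universal covering of $M$ is homothetic to a real, complex or quaternionic hyperbolic space or to the Cayley hyperbolic plane.
\end{thm}

\begin{thm}\label{mainP}
The Lin--Schmidt conjecture holds: a complete finite volume manifold satisfying \textup{(P)} is locally symmetric.
\end{thm}

The curvature in these theorems may a priori be unbounded and of both signs. To our knowledge they are the first hyperbolic rank-rigidity theorems above dimension three without a curvature hypothesis. The examples in \cite{lisc} show that finite volume is needed. The papers \cite{co,li} use a notion of rank which is weaker than (J) when $-1$ is not extremal; we return to it at the end.

Without curvature bounds there is no stable foliation or ideal boundary to begin with. Our substitute is a local action of $\SO_0(2,1)$ on a bundle of two-frames, with a three-parameter family of two-forms transverse to its orbits. One of these is the symplectic form on Jacobi fields, and rotating the frame through the angle $\pi$ deforms it to its negative. This forces certain Maslov indices and signatures to vanish, and rules out conjugate points and first integrals. We deduce that the metric is analytic and, by Gromov's extension of Singer's homogeneity theorem, that the transverse structure comes from a semisimple Lie algebra. In the hardest case each tangent sphere is fibered by great circles, possibly with singularities. A mean value inequality shows that there are none, apart from a six dimensional possibility attached to $G_2$ which is excluded by topology.

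Several ideas are borrowed. Maslov indices and recurrence were used to exclude conjugate points for Anosov geodesic flows by Ma\~n\'e \cite{ma}. Lemma \ref{alg} is a form of the Borel density argument \cite{zi}, and Section \ref{sec:hom} follows the strategy of Benoist, Foulon and Labourie \cite{bfl}. Differentiating the eigenvalue equation along tangent spheres, as in Lemma \ref{ab}, appears in \cite{sss}. Gluck and Gu related volume preserving great circle flows on $S^3$ to holomorphic maps \cite{glgu}, and Lemma \ref{mean} resembles the subharmonicity of Hodge norms along Teichm\"uller discs \cite{fo}.

Section \ref{sec:gen} constructs the two-forms, and Section \ref{sec:conj} contains the Maslov index argument. Analyticity is proved in Section \ref{sec:an} and local homogeneity in Section \ref{sec:hom}. Section \ref{sec:one} treats the great circle case and completes the proofs.

\section{\bf General structure}\label{sec:gen}

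Both theorems are immediate for surfaces. From now on $M$ is complete and connected, has finite volume, and has dimension $n\ge3$.

\subsection{Regular sets}

Our conventions are $R(x,y)=[\n_x,\n_y]-\n_{[x,y]}$ and $R_v=R(\cdot,v)v$. Put
$$K(x,y)z=R(x,y)z+\la y,z\ra x-\la x,z\ra y,\qquad K_v=K(\cdot,v)v .$$
Let $\pi:SM\to M$ be the unit tangent bundle, $\phi_t$ the geodesic flow and $X$ its generator. Vectors tangent to $SM$ and orthogonal to $X$ are identified with normal Jacobi fields, and with their initial data $(J,J')$. Almost every vector is recurrent in both time directions. Therefore, for a continuous function $u$ on an invariant open set,
\begin{equation}\label{rec}
u\circ\phi_t=e^{ct}u\ \text{ with } c\neq0\quad\text{implies}\quad u=0 .
\end{equation}

For $c>0$ let $\E_c(v)$ consist of the vectors in $v^\perp$ whose parallel translate $E$ along the geodesic of $v$ satisfies $R_{\dot\gamma}E=-c^2E$ at all times. It is the kernel of the quadratic form $\int_{-t}^t|R_{\dot\gamma}E+c^2E|^2$ for large $t$. Hence its dimension is upper semicontinuous, and it is a smooth bundle on any open set where the dimension is constant (compare \cite{cns}).

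\begin{defn}
A \emph{regular set} is a non-empty open invariant subset of $SM$ on which $\dim\E_1$ is a positive constant.
\end{defn}

\begin{lem}\label{dense}
If \textup{(J)} holds, then the union of the regular sets is dense.
\end{lem}

\begin{proof}
By semicontinuity it suffices to show that $\E_1(v)\ne0$ for recurrent $v$. The field in (J) solves $J''=J$, so $J=e^tE_++e^{-t}E_-$ with $E_\pm$ parallel. Say $E_+\neq0$. Choose $t_j\to\infty$ with $\phi_{t_j}v\to v$ and $E_+(t_j)\to e$. Since $K_{\dot\gamma}(E_++e^{-2t}E_-)=0$, we get $e\in\E_1(v)$.
\end{proof}

\subsection{The second fundamental form}

Fix a regular set $\U$. Write $\E=\E_1$, let $\F(v)$ be the orthogonal complement of $\E(v)$ in $v^\perp$, and let $k$ and $m$ be the ranks of $\E$ and $\F$. Both bundles are parallel along geodesics and invariant under $R_v$. For $\xi\in T\U$ and a section $e$ of $\E$, let $\II_\xi e$ be the $\F$-component of $\n_\xi e$. For $y,e\in\E(v)$ set
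$$a(y,e)=\II_{(0,y)}e,\qquad b(y,e)=\II_{(y,0)}e .$$

\begin{lem}\label{ab}
We have $K(v,e)e=0$ for $e\in\E(v)$, and $a$ and $b$ are skew-symmetric. If $y,e\in\E$ are parallel along a geodesic, then $b(y,e)$ is a Jacobi field, and
$$b=-a',\qquad 3a''=(R_v+4)a .$$
\end{lem}

\begin{proof}
Differentiating $K(e,v)v=0$ within one tangent space gives
\begin{equation}\label{vert}
K_v\dot e+K(e,\dot v)v+K(e,v)\dot v=0 .
\end{equation}
The inner product with $e$ is $2\la K(v,e)e,\dot v\ra=0$ for all $\dot v\perp v$, so $K(v,e)e=0$. Polarization and the Bianchi identity give $K(v,e)y=-K(v,y)e$ and $K(y,e)v=-2K(v,y)e$. Taking $\dot v=y$ in (\ref{vert}) now yields $K_va(y,e)=-3K(v,y)e$.

Consider a variation through geodesics with Jacobi field $J=fy$, where $f''=f$, and extend $e$ as a parallel section of $\E$ along each of them. Then $\n_t\n_se=R(v,J)e$, whose $\F$-component reads $(fb+f'a)'=fK(v,y)e$. Hence $b=-a'$ and $a-a''=K(v,y)e=-\frac13K_va$. For $y=e$ this says $a''=a$, so $a(e,e)\pm a'(e,e)=0$ by (\ref{rec}). Thus $a$ and $b$ are skew.

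The flow multiplies the vectors $y^\pm=(y,\pm y)$, $y\in\E$, by $e^{\pm t}$. Together with $X$ they span an invariant distribution, whose bracket tensor takes values in $\F\oplus\F$ and is invariant. So the $\F\oplus\F$-component of $[y^+,e^-]$ is a Jacobi field. Its value is the $\F$-component of $\n_{y^+}e-\n_{e^-}y$, which is $(b+a)(y,e)-(b-a)(e,y)=2b(y,e)$.
\end{proof}

\subsection{Two-frames and the net}

Let $Z$ be the manifold of pairs $(v,e)$ with $v\in\U$ and $e\in\E(v)$ a unit vector. Let $X$ and $H$ generate parallel transport of $(v,e)$ in the directions $v$ and $e$, and let $V$ generate the rotation of $v$ towards $e$. By Lemma \ref{ab} these fields are tangent to $Z$, and $R(v,e)$ acts on $v,e$ as it does in the hyperbolic plane. They therefore define a local action of $\SO_0(2,1)$. The flow of $X$, still denoted by $\phi_t$, is complete and preserves a finite smooth measure.

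With $dx$ the differential of the footpoint, the forms
$$\theta_0=\la\n v,e\ra,\qquad\theta_1=\la v,dx\ra,\qquad\theta_2=\la e,dx\ra$$
are dual to $V,X,H$. Let $W$ be their common kernel. A vector $\xi\in W$ is described by its components $(\xi_0,\xi_1,\xi_2)=(dx,\n v,\n e)$. These are orthogonal to $v$ and $e$, and are subject only to the condition that the $\F$-component of $\xi_2$ be $\II_{(\xi_0,\xi_1)}e$. Differentiation gives
$$d\theta_0=\theta_1\wedge\theta_2+\w_0,\qquad d\theta_1=\theta_0\wedge\theta_2+\w_1,\qquad d\theta_2=-\theta_0\wedge\theta_1+\w_2,$$
where the $\w_j$ annihilate $X,H,V$, and on $W$
\begin{equation}\label{net}
\begin{aligned}
\w_j(\xi,\eta)&=\la\xi_j,\eta_0\ra-\la\eta_j,\xi_0\ra\qquad(j=1,2),\\
\w_0(\xi,\eta)&=\la K(v,e)\xi_0,\eta_0\ra-\la\xi_1,\eta_2\ra+\la\eta_1,\xi_2\ra .
\end{aligned}
\end{equation}
We call the family $\w_h=\sum h_j\w_j$, $h\in\R^3$, the \emph{net}. By Cartan's formula the local action preserves $W$ and transforms the net by linear changes of $h$ preserving $q(h)=h_1^2+h_2^2-h_0^2$. In particular $\phi_t^*\w_h=\w_{s_th}$ for a one-parameter group $s_t$, given by
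$$\phi_t^*\w_1=\w_1,\qquad\phi_t^*(\w_2\pm\w_0)=e^{\pm t}(\w_2\pm\w_0),$$
and $V$ rotates $\w_1$ through the forms $\w^\psi=\cos\psi\,\w_1+\sin\psi\,\w_2$.

The kernel of $\w_1$ is $\N=\{(0,0,y):y\in\E,\ y\perp e\}$. The quotient $\J=W/\N$ is the symplectic space of Jacobi fields orthogonal to $v$ and $e$. The vertical space $L=\{\xi\in W:\xi_0=0\}$ is isotropic for every $\w^\psi$, and is maximal isotropic for $\w_1$.

\subsection{Recurrence and algebraic groups}

\begin{lem}\label{alg}
Let $s_t$ be a one-parameter group of transvections in $S=\SO_0(l,1)$, $l\ge2$, and let $G$ be a real linear algebraic group.
\begin{enumerate}
\item Let $\{s_t\}\times G$ act algebraically on a real variety, and suppose that $(s_{t_j},g_j)\sigma\to\sigma$ with $t_j\to\infty$. Then the stabilizer of $\sigma$ contains elements $(s_{\tau_j},\mu_j)$ with $t_j-\tau_j\to0$ and $g_j\mu_j^{-1}\to1$. It also contains a group $(s_t,e^{tD})$ with $D$ diagonalizable over $\R$.
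\item Let $S$ act locally on a manifold, with $s_t$ acting as a complete flow for which almost every point is recurrent. Assign to each point $z$ a $G$-orbit $\sigma(z)$ in an algebraic representation of $S\times G$, equivariantly and with continuous local representatives. Then $\sigma(z)$ is $S$-invariant for almost every $z$.
\end{enumerate}
\end{lem}

\begin{proof}
Orbits of real algebraic groups are locally closed \cite[\S3.1]{zi}, so the orbit map is open onto the orbit. This gives the $(s_{\tau_j},\mu_j)$. The stabilizer contains the hyperbolic part of the Jordan decomposition of such an element and all its real powers, which gives $D$.

In (2), the subgroup of $S$ preserving $\sigma(z)$ contains $s_t$ when $z$ is recurrent, by (1). By Fubini's theorem, for almost every $z$ almost every nearby point of its local orbit is recurrent. The subgroup then contains the conjugates of $s_t$ by almost all small elements, and these generate the simple group $S$.
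\end{proof}

An \emph{automorphism of the net over} $s\in\SO_0(2,1)$ is an element $g\in\GL(W)$ with $g^*\w_h=\w_{sh}$ for all $h$. Call $z\in Z$ \emph{good} if it is recurrent and its net has an automorphism over every $s$. By Lemma \ref{alg}, almost every point is good.

\section{\bf Conjugate points and invariant quadratic forms}\label{sec:conj}

Throughout this section $\U$ is a regular set. The following theorem takes the place of a curvature hypothesis in the rest of the paper.

\begin{thm}\label{key}
\begin{enumerate}
\item No geodesic of $\U$ has conjugate points.
\item Let $\Theta$ be a continuous, flow invariant, positive semidefinite quadratic form on a continuous invariant subbundle of $\F\oplus\F\subset T\U$. Then $\Theta=0$.
\end{enumerate}
\end{thm}

\subsection{Linear algebra at a good point}

Fix a good point $z$, and let $e^{tD}$ be the automorphisms over $s_t$ given by Lemma \ref{alg}. Choose a compatible complex structure on $\J$ for which $D$ is symmetric. The \emph{winding} of a path of Lagrangians in $\J$ is the change in the argument of $\det^2$ along it. A path is \emph{positive} if its velocity is a definite quadratic form, with the sign that occurs for the path of Jacobi fields vanishing at time $t$. We use two standard facts \cite{rosa}. A path transverse to a fixed Lagrangian has winding bounded in terms of $\dim\J$. A positive path of bounded winding meets a fixed Lagrangian only finitely often.

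Let $\V_t$ be the set of subspaces of $W$ of dimension $\dim L$ which are isotropic for $\w_1$ and for $\cosh t\,\w_2+\sinh t\,\w_0$. Each defines a Lagrangian in $\J$. Put $\V=\{(t,L'):L'\in\V_t\}$.

\begin{lem}\label{maslov}
The space $\V$ is locally path connected, and the paths in $\V$ have uniformly bounded winding.
\end{lem}

\begin{proof}
As $z$ is good, all the forms $\w^\psi$ have the same rank. A loop in $\V_0$ therefore defines a loop of Lagrangians in $W/\ker\w^\psi$ for each $\psi$. Its Maslov index is independent of $\psi$ and $\w^\pi=-\w_1$, so the index is zero. Since $\V_0$ is a compact real algebraic set, $\arg\det^2$ has a continuous and bounded branch on it.

We have $\V_t=e^{-tD}\V_0$, so $\V\cong\R\times\V_0$. Any path in $\V$ is thus homotopic, with fixed ends, to a path in $\V_0$ preceded and followed by paths of the form $e^{-tD}L'$. The latter stay transverse to the orthogonal complement of $L'$, because $e^{-tD}$ is positive definite.
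\end{proof}

\begin{lem}\label{signature}
Let $\nu$ be a nilpotent endomorphism of $W$ which is skew for every $\w_h$. Then the symmetric form $\w_1(\cdot,\nu\,\cdot)$ has signature zero.
\end{lem}

\begin{proof}
We claim that $\im\nu\cap\ker\w^\psi=0$ for all $\psi$. Granting this, the forms $\w^\psi(\cdot,\nu\,\cdot)$ have constant rank and hence constant signature, and the lemma follows from $\w^\pi=-\w_1$.

For $y\in\E$ orthogonal to $e$, put $n_y=(0,0,y)$ and $n_y'=(0,y,a(y,e))$. By (\ref{net}),
$$\w_1(n_y',\cdot)=\w_2(n_y,\cdot),\qquad\w_0(n_y,n_y'+\N)=|y|^2 .$$
The first equation determines $n'_y$ modulo $\N$. So the norm $|y|$ on $\N$ is determined by the net and is preserved by $e^{t\nu}$. As $\nu$ is nilpotent, $\nu\N=0$. Conjugating $\nu$ by automorphisms over rotations shows that $\nu$ annihilates every $\ker\w^\psi$. Choose a smooth curve $n(\psi)\in\ker\w^\psi$ through $n_y$. Its derivative at $0$ is $-n_y'$ modulo $\N$, so $\nu n_y'=0$. If now $n_y=\nu\xi$, then $|y|^2=-\w_0(\xi,\nu n_y')=0$. This proves the claim for $\psi=0$, and conjugation gives it for all $\psi$.
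\end{proof}

\begin{lem}\label{periodic}
Let $P_t$, $t\in\R$, be a positive path of Lagrangians in $\J$ with bounded winding. Suppose that $\mu P_{t+t_*}=P_t$ for some $t_*>0$ and a symplectic map $\mu$ with unipotent part $e^\nu$. Then the $P_t$ are pairwise transverse. If $\mu$ has an eigenvalue of modulus one, then $\w_1(\cdot,\nu^j\,\cdot)$ has non-zero signature for some odd $j$.
\end{lem}

\begin{proof}
In the chart of Lagrangians transverse to a given one, a positive path is a strictly increasing family of quadratic forms. So if $P_t$ and $P_{t'}$ meet, the path meets every Lagrangian between the times $t$ and $t'$. By periodicity this happens in infinitely many disjoint intervals, which contradicts bounded winding.

In the chart transverse to $P_0$, the forms representing $P_t$ for $t>0$ increase from $-\infty$. They remain below the form representing $P_{-1}$, since the difference never degenerates. Hence $\Lambda=\lim_{t\to\infty}P_t$ exists and is transverse to $P_0$, and likewise to every $P_t$. It is $\mu$-invariant. By monotonicity $\mu P_0$ is the graph of a map $\Phi:P_0\to\Lambda$ with $\w_1(\cdot,\Phi\,\cdot)$ definite.

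Let $E\subset\J\otimes\C$ be the sum of the generalized eigenspaces $E_\zeta$ with $|\zeta|=1$, and assume $E\neq0$. Being symplectic, $E$ is not contained in $\Lambda_\C$. Let $p\ge1$ be minimal with $\nu^pE\subset\Lambda_\C$. Take $\xi\in E_\zeta$ and write $\eta=\nu^{p-1}\xi=u+\lambda$ with $u\in (P_0)_\C$ and $\lambda\in\Lambda_\C$. Then $\mu\eta\equiv\zeta\eta$ modulo $\Lambda_\C$, which gives
$$\bar\zeta\mu u-u=\Phi u,\qquad\w_1(\bar\eta,\bar\zeta\mu\lambda-\lambda)=\w_1(\bar\zeta\mu^{-1}\bar\eta-\bar\eta,\lambda)=0 .$$
Also $\w_1(\bar\eta,\nu^i\eta)=-\w_1(\nu\bar\eta,\nu^{i-1}\eta)=0$ for $i\ge2$. Therefore
$$(-1)^{p-1}\w_1(\bar\xi,\nu^{2p-1}\xi)=\w_1(\bar\eta,\nu\eta)=\w_1(\bar\eta,\bar\zeta\mu\eta-\eta)=\w_1(\bar u,\Phi u).$$
Distinct $E_\zeta$ are orthogonal for the Hermitian form on the left, so it is semidefinite and non-zero on $E$. The remaining generalized eigenspaces are orthogonal to $E$. They make up two isotropic subspaces, $|\zeta|>1$ and $|\zeta|<1$, and contribute nothing to the signature.
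\end{proof}

\subsection{Closing up a recurrent orbit}

\begin{proof}[Proof of Theorem \ref{key}]
Pull $\Theta$ back to a form on a subbundle $W'\subset W$ containing $\N$. Let $z$ be good, with $\phi_{t_j}z\to z$, and trivialize $W$ near $z$. Apply Lemma \ref{alg}(1) to the triple consisting of the net, $W'$ and $\Theta$, with $g_j=d\phi_{t_j}$. We obtain automorphisms $\mu_j$ of the net at $z$, over $s_{\tau_j}$, which preserve $W'$ and $\Theta$ and satisfy $t_j-\tau_j\to0$ and $g_j\mu_j^{-1}\to1$.

The spaces $L_t=d\phi_t^{-1}L(\phi_tz)$ lie in $\V_t$ and form a positive path. Moreover $\mu_jL_{t_j+t}\to L_t$ in $C^1$ for $|t|\le1$. Fix a large $j$ and write $\mu=\mu_j$. A $C^1$-small change of $L_t$ on $[t_j-1,t_j]$ produces a positive path $P_t$, $t\in\R$, with $\mu P_{t+t_j}=P_t$ and with $P_t=L_t/\N$ for $0\le t\le t_j-1$.

This path has bounded winding. Indeed, $\mu$ acts on $\V$ by $(t,L')\mapsto(t-\tau_j,\mu L')$. Since $\mu(t_j,L_{t_j})$ is close to $(0,L_0)$, a short path $c$ in $\V$ joins them. Follow $(t,L_t)$, $0\le t\le t_j$, by $\mu^{-1}c$, and continue periodically. The result is a path in $\V$ whose projection is homotopic to $P_t$ over each period, so Lemma \ref{maslov} applies.

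By Lemma \ref{periodic} the spaces $L_t/\N$, $0\le t\le t_j-1$, are pairwise transverse. The Jacobi fields in the direction $e$ solve $f''=f$. Letting $j\to\infty$, we find that the geodesic ray of $z$ has no conjugate points. Good points are dense and conjugate points persist under perturbation, so (1) follows.

If $\Theta\ne0$, choose $z$ with $\Theta_z\ne0$. Then $\mu$ acts isometrically on the non-zero subquotient $W'/\ker\Theta$ of $\J$, so it has an eigenvalue of modulus one on $\J$. Its unipotent part $e^\nu$ is an automorphism of the net over the identity, so each odd power of $\nu$ is skew for all $\w_h$. Lemmas \ref{signature} and \ref{periodic} now contradict each other.
\end{proof}

\begin{cor}\label{integrals}
A smooth flow invariant function $u$ on a regular set is locally constant.
\end{cor}

\begin{proof}
The form $du$ vanishes on $X$, on the vectors $y^\pm$ by (\ref{rec}), and on $\F\oplus\F$ by Theorem \ref{key} applied to $du^2$.
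\end{proof}

\begin{cor}\label{tower}
On a regular set $b=0$, and $a$ takes values in $\E_2$.
\end{cor}

\begin{proof}
Let $J_{ij}$ be the Jacobi fields $b(e_i,e_j)$ for an orthonormal basis $\{e_i\}$ of $\E$. Theorem \ref{key} applied to $\sum\w_1(\cdot,J_{ij})^2$ gives $b=0$. Then $a'=0$ and $R_va=-4a$ by Lemma \ref{ab}.
\end{proof}

\section{\bf Hyperbolic subspaces and analyticity}\label{sec:an}

For the remainder of the paper $M$ also satisfies (J). By Lemma \ref{dense} and Theorem \ref{key}, it has no conjugate points.

\subsection{Reduction to $a=0$}

\begin{lem}\label{onto}
Every non-empty open invariant set $\U\subset SM$ projects onto $M$.
\end{lem}

\begin{proof}
Suppose $p\notin\pi(\U)$. Let $v\in\U$ be recurrent, and lift its geodesic to a geodesic $\gamma$ of the universal covering. There are times $t_j\to\infty$ and lifts $p_j$ of $p$ with $d(\gamma(t_j),p_j)\le c$. Let $\psi_j(t)$ be the angle between $\dot\gamma(t)$ and the direction to $p_j$. As $\gamma$ is minimizing, the first variation formula gives
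$$\int_0^{t_j}(1-\cos\psi_j)\,dt=t_j-d(\gamma(0),p_j)+d(\gamma(t_j),p_j)\le2c .$$
The direction to $p_j$ does not belong to $\U$. So $\psi_j(t)$ has a positive lower bound, independent of $j$, while $\phi_tv$ is in a fixed small neighborhood of $v$. The orbit spends infinite time there, a contradiction.
\end{proof}

\begin{prop}\label{reduce}
After rescaling the metric, there is a regular set on which $a=b=0$.
\end{prop}

\begin{proof}
Start with any regular set. If $a\not\equiv0$, then $\E_2\neq0$ on a non-empty open invariant set by Corollary \ref{tower}. The subset where $\dim\E_2$ is smallest is regular for the metric with lengths doubled, and we repeat the argument there. By Lemma \ref{onto}, after $j$ steps the original metric has a plane of curvature $-4^j$ at every point. So the process stops.
\end{proof}

Fix this scaling and such a set $\U$. If $m=0$, then $K_v=0$ on an open subset of each tangent sphere and $M$ is real hyperbolic. \emph{We assume from now on that $m>0$.}

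\subsection{The frame bundle}

Let $\B$ be the bundle of orthonormal frames $(e_1=v,e_2=e,\dots,e_{k+1})$ of $\widehat\E(v)=\R v\oplus\E(v)$, for $v\in\U$. Since $a=b=0$, rotations of the frame and parallel transport along the $e_i$ are tangent to $\B$. In particular $K(x,y)y=0$ for $x\in\widehat\E$ and $y$ in an open subset of $\widehat\E$. Hence $K(x,y)z=0$ for all $x,y,z\in\widehat\E$. We obtain a local action of $S=\SO_0(k+1,1)$ on $\B$. Its orbits, called \emph{leaves}, consist of frames of totally geodesic submanifolds of curvature $-1$.

Let $\fs$ be the Lie algebra of $S$. Using the frame, regard vectors of $\widehat\E$ as infinitesimal transvections in $\fs$, and extend their inner product to an invariant form on $\fs$. The forms $\la e_i,dx\ra$ and $\la\n e_i,e_j\ra$ are the components of an $\fs$-valued form $\theta$ which restricts to the Maurer--Cartan form on leaves. Put
$$\Omega=d\theta+\tfrac12[\theta,\theta],\qquad\w_h=\la h,\Omega\ra\quad(h\in\fs).$$
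As in (\ref{net}), $\Omega$ annihilates the leaf directions, and the local action transforms $\theta$ by the adjoint representation. \emph{From here on $W$ denotes $\ker\theta\cong\F\oplus\F$}, and $L\subset W$ its vertical subspace. On this space $\w_v=\w_1$ is symplectic, $\w_e=\w_2$, and $\w_0$ corresponds to a rotation of the plane of $v$ and $e$. When $k=1$ nothing has changed.

For $y\in\E$ define $T_y$ by $\w_v(T_y\,\cdot,\cdot)=\w_y$, and define $T_0$ from $\w_0$ in the same way. By Lemma \ref{alg}(2), the polynomial $\det\w_h$ on $\fs$ is $S$-invariant up to a character, hence invariant. This holds almost everywhere and so everywhere. Consequently
\begin{equation}\label{det}
\det(h_1+h_2T_e+h_0T_0)=q(h)^m,\qquad\det(t+T_y)=(t^2+|y|^2)^m .
\end{equation}
The first polynomial is the square of a Pfaffian, so $m$ is even.

The local action identifies the spaces $W$ along a small piece of a leaf with one vector space. If $\Sigma\subset M$ is the corresponding totally geodesic submanifold, each $\xi\in W$ becomes a normal field $\xi_0$ along $\Sigma$, and for $w$ tangent to $\Sigma$,
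$$\w_w(\xi,\eta)=\la\n_w\xi_0,\eta_0\ra-\la\n_w\eta_0,\xi_0\ra .$$
The vertical space over $x\in\Sigma$ is $L(x)=\{\xi:\xi_0(x)=0\}$. Its derivative $dL(w):L\to W/L\cong\F$ sends $\xi$ to $-\n_w\xi_0$. It follows that $T_y$ preserves $L$ and that
\begin{equation}\label{CR}
dL(y)=dL(v)\circ T_y .
\end{equation}

\subsection{Analyticity}

\begin{prop}\label{analytic}
The metric of $M$ is real analytic.
\end{prop}

\begin{proof}
Restrict (\ref{CR}) to a hyperbolic disc in $\Sigma$ with an analytic frame field $(v,e)$. Write $L(x)$ as the graph of a map $\Phi(x)$ from the vertical to the horizontal subspace at the center. Then (\ref{CR}) is a system $\partial_e\Phi=(\partial_v\Phi)\,\tau(x,\Phi)$ with $\tau$ analytic. Along the solution $\tau$ represents $T_e|_L$, whose eigenvalues are $\pm i$ by (\ref{det}), so the system is elliptic. Smooth solutions of analytic elliptic systems are analytic, with Cauchy estimates controlled by the coefficients, the ellipticity and finitely many derivatives of the solution \cite{fr,mo}. These data depend continuously on the frame at the center. So $\Phi$ is analytic, with estimates locally uniform on $\B$.

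Let $Y(t)$ be the Jacobi tensor on $\F$ along the geodesic of $v$ with $Y(0)=1$ and $Y'(0)=0$, written in a parallel frame, and let $Q=Y^{\mathsf T}Y$. Then
$$\Phi'=-Q^{-1},\qquad Y'=\tfrac12YQ^{-1}Q',\qquad R_{\dot\gamma}|_\F=-Y''Y^{-1}.$$
Hence $R_{\dot\gamma}$ is analytic in $t$, and
\begin{equation}\label{cauchy}
\|(\n_v^jR)(\cdot,v)v\|\le c^{j+1}j!\qquad(j\geq0)
\end{equation}
locally uniformly for $v\in\U$.

Fix $p\in M$. By Lemma \ref{onto}, (\ref{cauchy}) holds for an open set of directions at all points near $p$. A polynomial of degree $d$ which is bounded by $1$ on a fixed open subset of $\R^n$ is bounded by $c_1^d$ on the unit ball of $\C^n$. So, with a larger $c$, (\ref{cauchy}) holds near $p$ for all complex $v$ of norm at most one. Thus $R_{\dot\gamma}(t)$ equals its Taylor series along every geodesic from $p$, and $t^2R_{\dot\gamma}(t)$ is an analytic function of $t\dot\gamma(0)$ near $0\in T_pM$. Solving the Jacobi equation shows that the metric is analytic in normal coordinates at $p$. These charts are analytically compatible, since isometries between analytic metrics are analytic.
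\end{proof}

\section{\bf Local homogeneity and the case $k\ge2$}\label{sec:hom}

A tensor field is called \emph{rigid} here if a local diffeomorphism which is tangent to the identity at a point, and preserves the one-jet of the field there, has trivial two-jet. Its \emph{Killing fields} are the vector fields preserving it. We use the following theorem \cite[\S1.6]{gr}; see also \cite{be}.

\begin{thm}[Gromov]\label{gromov}
The germs of Killing fields of a smooth rigid tensor field at a point form a finite dimensional Lie algebra. There is an integer $r$ with the following property. If the $r$-jets of the field at all points of a non-empty open set are equivalent under local diffeomorphisms, then the local Killing fields span the tangent spaces on a non-empty open subset.
\end{thm}

\begin{lem}\label{homog}
After replacing $\U$ by a smaller regular set, the local Killing fields of $\theta$ span $T\B$.
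\end{lem}

\begin{proof}
The pair $(\theta,d\theta)$ is rigid. To see this, let $\mathsf s$ be the Hessian of a diffeomorphism as in the definition. Each endomorphism $\mathsf s(\xi,\cdot)$ annihilates $\theta$ and $\Omega$. So it takes values in $W$, vanishes on the leaf directions $\ker\Omega$, and commutes with $T_e$ and $T_0$. By symmetry,
$$T_eT_0\,\mathsf s(\xi,\eta)=\mathsf s(T_0\xi,T_e\eta)=T_0T_e\,\mathsf s(\xi,\eta).$$
If $\mathsf s\ne0$, then $T_e$ and $T_0$ have a common complex eigenvector in the span of its values. By (\ref{det}) the irreducible polynomial $q$ would then have a linear factor.

Let $G$ be the group of $(r+1)$-jets of coordinate changes fixing the origin. The $r$-jet of $(\theta,d\theta)$ at a point is a $G$-orbit in a representation of $\mathrm O(k+1,1)\times G$. By Rosenlicht's theorem \cite{ro}, finitely many invariant regular functions separate the complex orbits of this product in a dense invariant open subset of the Zariski closure of the jets that occur. They define smooth flow invariant functions on a regular subset of $\U$, and these are locally constant by Corollary \ref{integrals}. Over a small connected open set the jets therefore lie in one complex orbit, and by continuity in one orbit of $S\times G$. By Lemma \ref{alg}(2) this is a single $G$-orbit, so Theorem \ref{gromov} applies. Finally, the flow and the action of $\mathrm O(k)$ carry Killing fields to Killing fields, so the open set where these span is the preimage of a regular set.
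\end{proof}

Fix $z\in\B$. Let $\fg$ be the algebra of germs of Killing fields at $z$, with Killing form $\beta$. Let $\fa$ be the subalgebra of fields tangent to the leaf of $z$, and $\fh$ that of fields vanishing at $z$. Then $\fg/\fa=W$. Evaluating at $z$, we have for $\xi,\eta\in\fg$
\begin{equation}\label{bracket}
\theta[\xi,\eta]=d\theta(\xi,\eta)=\Omega(\xi,\eta)-[\theta\xi,\theta\eta].
\end{equation}
In particular $-\theta:\fa\to\fs$ is a surjective homomorphism with kernel $\fh$.

\begin{prop}\label{model}
The algebra $\fg$ is semisimple, and $\fa=\fs'\oplus\fh$ is a sum of ideals with $\fs'\cong\fs$. Let $\rho(h)$ be the infinitesimal action on $W$ of the flow of the field $\kappa_h\in\fs'$ with $\theta(\kappa_h)=h$. After scaling $\beta$ and identifying $W$ with an $\fs'$-submodule of $\fg$,
\begin{equation}\label{rho}
\w_h=\beta(\rho(h)\,\cdot,\cdot).
\end{equation}
If $k$ is odd, then either $\rho(v)^2=\frac14$, or else $k=1$, $n=6$ and $W$ is the sum of two copies of $\Sym^3\R^2$.
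\end{prop}

\begin{proof}
By Cartan's criterion $\fa\cap\fa^\perp$ is a solvable ideal of $\fa$, so it lies in $\fh$. Thus $\theta_1=\la v,dx\ra$, restricted to $\fa^\perp$, descends to a linear form on $W'=\fa^\perp/(\fa\cap\fa^\perp)\subset W$. This subspace and form depend only on $v$, are flow invariant, and are smooth of locally constant rank by local homogeneity. Theorem \ref{key}(2), applied to the square of the form, gives $\theta_1(\fa^\perp)=0$. By (\ref{bracket}), $\theta(\fa^\perp)$ is an ideal of the simple algebra $\fs$. Hence
$$\fa^\perp\subset\ker\theta .$$
In particular the ideal $\ker\beta$ lies in $\ker\theta$, and then in $\fh$ by (\ref{bracket}). A transitive algebra of vector fields has no non-zero ideal inside its isotropy, so $\fg$ is semisimple.

Put $\fs'=(\ker\theta)^\perp\subset\fa$. As an $\fa$-module it is dual to $\fg/\ker\theta=\fs$. So it is an ideal of $\fa$ which commutes with $\fh$, and it is irreducible with $[\fa,\fs']=\fs'$. If it were contained in $\fh$ it would be an abelian ideal. Then $\fs'=[\fa,\fs']$ would act trivially on the composition factors of the $\fa$-module $\fg$, giving $\beta(\fs',\fa)=0$ and $\fa\subset\ker\theta$, which is false. Therefore $\fa=\fs'\oplus\fh$, and $\fg=\fs'\oplus\ker\theta$ is an orthogonal sum.

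The restriction of $\beta$ to $\fs'$ is a non-zero real multiple of the invariant form fixed above. (For $k=2$, note that the two simple factors of $\fs'\otimes\C$ are conjugate and so have equal Dynkin indices.) By (\ref{bracket}), $\w_h(\xi,\eta)$ is then a fixed multiple of $\beta([\kappa_h,\xi],\eta)$ for $\xi,\eta\in\ker\theta$. Identifying $W$ with an invariant complement of $\fh$ in $\ker\theta$ gives (\ref{rho}).

The element $2\kappa_v$ is the semisimple member of an $\mathfrak{sl}_2$-triple. Since $\w_v$ is non-degenerate, it has no zero weight on $W$, so all its weights on $W$ are odd. Its centralizer lies in $\fs'\oplus\fh$. Hence a Cartan subalgebra of $\fs'_\C$ containing $\kappa_v$ extends to one of $\fg_\C$ for which the root vectors of $\fs'_\C$ remain root vectors. If $k$ is odd, $2\kappa_v$ is a coroot of $\mathfrak{so}(k+2,\C)$ and therefore of $\fg_\C$, and its weights are Cartan integers. Odd Cartan integers equal $\pm1$, except for the coroot of a short root of a factor $G_2$. In that case the weights $\pm3,\pm2,\pm1$ have multiplicities $2,1,2$, which is the second alternative.
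\end{proof}

\begin{thm}\label{k2}
If $k\ge2$, then $M$ is locally symmetric and negatively curved.
\end{thm}

\begin{proof}
Near $x_0\in\Sigma$, compare $L(x)$ with the family $e^{\rho(w)}L(x_0)$, where $x=\exp_{x_0}w$. Since $\kappa_w$ is a Killing field inducing a transvection of $\Sigma$, both families are invariant under the operators $T_y$ at $x$. The difference of their derivatives,
$$\delta(w)=dL(w)-\rho(w):L\to W/L,$$
therefore commutes with every $T_y$. By (\ref{CR}) and (\ref{rho}), $\delta(e)=\delta(v)T_e$. For orthonormal $e,y\in\E$ we get $\delta(v)T_eT_y=T_y\delta(v)T_e=\delta(v)T_yT_e$. So $T_e$ and $T_y$ commute on $L/\ker\delta(v)$. If this space were non-zero, (\ref{det}) would give a linear factor of $t_0^2+t_1^2+t_2^2$. Hence $\delta(v)=0$.

Along a geodesic of $\U$, $\rho(v)$ is a fixed operator on the Jacobi fields in $\F$, because the flow preserves $\kappa_v$. The equation $\delta(v)=0$ says that $-\rho(v)J$ takes the value $J'(t)$ whenever $J(t)=0$. Thus $-\rho(v)J=J'+PJ$ for a field $P(t)$ of endomorphisms of $\F$. As this is a Jacobi field for every $J$, we have in a parallel frame
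$$P'=0,\qquad R_{\dot\gamma}'=[R_{\dot\gamma},P].$$
The characteristic polynomial of $R_v$ is therefore flow invariant on $\U$. By Corollary \ref{integrals} and analyticity it is constant on $SM$. As $m>0$, the eigenspaces of $R_v$ split the tangent bundle of $S^{n-1}$ non-trivially. So $n$ is even and $k=n-1-m$ is odd.

Proposition \ref{model} now gives $\frac14J=\rho(v)^2J=2PJ'+(P^2-R_{\dot\gamma})J$ for all $J$. Hence $P=0$, and $R_v=-\frac14$ on $\F$. Consequently $(\n_vR)(\cdot,v)v=0$ on $\U$, and by analyticity on $SM$. This is equivalent to $\n R=0$.
\end{proof}

\section{\bf The case $k=1$}\label{sec:one}

In this section $k=1$, so that $\B=Z$. We write $T=T_e$. Vectors of $L$ have the form $(0,f,Cf)$ with $f\in\F$, and the endomorphism $C$ of $\F$ represents $T|_L$. Its eigenvalues are $\pm i$.

\subsection{A singular great circle fibration}

\begin{lem}\label{Pi}
Near each point of $M$ there is an analytic map $\Pi:TM\to\Lambda^2TM$, a homogeneous polynomial on each fiber, such that $\Pi(v)\in v\wedge\E_1(v)$ for unit $v$ and the complex zero set of $\Pi$ has codimension at least two. It is unique up to a nowhere vanishing function on $M$, and $\n_X\Pi=\lambda(v)\Pi$ for a local one-form $\lambda$ on $M$.
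\end{lem}

\begin{proof}
By analyticity, $\R v\oplus\E_1(v)$ is the common kernel of the operators $(\n_v^jK)(\cdot,v)v$, and it has dimension two for generic $v$. In a local frame these operators are matrices over the ring of polynomials in $v$ whose coefficients are analytic germs at the given point. This ring is factorial. Let $\Pi$ be the Pl\"ucker vector of the generic kernel, scaled to have coprime components. Its complex zero set then contains no hypersurface over a small neighborhood. The ratio of two such maps is homogeneous and has neither zeros nor poles, so it is a function on $M$. Finally $\n_X\Pi$ is proportional to $\Pi$. By coprimality the factor lies in the ring, and it has degree one.
\end{proof}

Put $F=|\Pi|^2$. The set $\{F>0\}\subset SM$ is well defined, invariant, connected and of full measure. The line bundle $\E$ extends over it analytically by means of $\Pi$, and we now let $Z$ be the resulting double cover of $\{F>0\}$. All analytic identities obtained so far continue to hold on $Z$.

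By Proposition \ref{model} there is an $l\in\{1,3\}$ such that, on an open set,
\begin{equation}\label{tensor}
W=\Sym^l\R^2\otimes U,\qquad\w_h=\varpi(\rho(h)\,\cdot,\cdot)\otimes\w_U .
\end{equation}
Here $\varpi$ is the invariant symplectic form of $\Sym^l\R^2$, and $(U,\w_U)$ is a symplectic space, of dimension two if $l=3$. In fact the net has this form at every point of $Z$. For $T\pm T_0$ act on the weight basis of $\Sym^l\R^2$ as the two shifts with non-zero coefficients, so they generate its full endomorphism algebra. The polynomial relations between $T$ and $T_0$ persist, so $W$ is everywhere a module over this algebra. Since $T$ and $T_0$ are self-adjoint for $\w_1$, Schur's lemma gives (\ref{tensor}).

\begin{lem}\label{circle}
The field $V$ is complete on $Z$ and preserves $F$ and the Liouville measure.
\end{lem}

\begin{proof}
Its local flow is $\Psi_\psi(v)=\cos\psi\,v+\sin\psi\,e$, with Jacobian $\det(\cos\psi+\sin\psi\,C)=1$. Extend $e$ holomorphically to a small open subset of the complexified unit tangent bundle. By continuation $\Psi_\psi$ has Jacobian one for every $\psi\in\C$, and $\Pi\circ\Psi_\psi=c_\psi\,v\wedge e$ for a holomorphic function $c_\psi$. A zero of $c_\psi$ would give a hypersurface of zeros of $\Pi$. So for real $v$, the function $\psi\mapsto c_\psi(v)$ is a real trigonometric polynomial without complex zeros. It is therefore constant, and the whole great circle lies in $\{F>0\}$.
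\end{proof}

Thus $S=\SO_0(2,1)$ acts on $Z$ and preserves a finite measure. Define
$$\ell=L_\C\cap\ker(\w_1+i\w_2)=\{(0,f,if):Cf=if\}.$$

\begin{lem}\label{mean}
We have $\dim_\C\ell=\frac12\dim U$, and $dF$ vanishes on $\ell$.
\end{lem}

\begin{proof}
Identify the spaces $W$ along an orbit of $S$, so that $L$ and $\ell$ depend on a point of the hyperbolic plane. The nilpotent element $v+ie\in\fs_\C$ annihilates one line of $\C^2$. In a suitable basis this line is spanned by $w_\tau=(1,\tau)$, where $\tau$ is the coordinate of the disc model. By (\ref{tensor}),
$$\ker(\w_1+i\w_2)=w_\tau^l\otimes U_\C .$$
The Lie derivative of $\w_1+i\w_2$ along $X+iH$ vanishes, so $v+ie$ is a multiple of $\partial/\partial\bar\tau$. On this kernel, the Hermitian form $\|\xi\|^2=\frac1{2i}\w_0(\xi,\bar\xi)$ is
$$\|w_\tau^l\otimes u\|^2=(1-|\tau|^2)^l\,(u,u),$$
where $(u,u)$ is a fixed real multiple of $i\w_U(u,\bar u)$ and so has split signature. By (\ref{net}), $\|(0,f,if)\|^2=|f|^2$. Hence $\ell=w_\tau^l\otimes\Lambda(\tau)$ for a positive definite subspace $\Lambda(\tau)\subset U_\C$. This subspace has half the dimension of $U$: for $l=1$ because $T^2=-1$, and for $l=3$ because it is non-zero.

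If $\xi$ is a section of $\ell$, its derivative along $v+ie$ lies in $w_\tau^l\otimes U_\C$, and it lies in $L_\C$ by (\ref{CR}). So $\Lambda(\tau)$ is holomorphic in $\tau$. It is a graph over $\Lambda(0)$ with values in the negative definite space $\Lambda(0)^\perp$. Every unit vector of $\ell(0)$ therefore extends to a holomorphic section $\xi$ of $\ell$ with
$$\|\xi(\tau)\|^2\le(1-|\tau|^2)^l .$$

The form $\alpha=d\log F-2\pi^*\lambda$ is globally defined on $Z$. It annihilates $X$ and $V$ by Lemmas \ref{Pi} and \ref{circle}, and $H$ because a quarter turn carries $X$ to $H$. Its Lie derivatives along these fields are thus contractions of $-2\pi^*d\lambda$, and they vanish on $L$. It follows that $\alpha(\xi(\tau))$ is holomorphic.

Let $N:Z\to\R$ be the norm of $\alpha|_\ell=d\log F|_\ell$, and choose $\xi(0)$ to realize it. Since $|\alpha(\xi)|^{1/2}$ is subharmonic, the mean of $N^{1/2}$ over the circle $|\tau|=\frac12$ is at least $(4/3)^{l/4}$ times its value at the center. Integrating over $Z$ and using the invariance of the measure,
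$$\int_ZN^{1/2}\ \ge\ (4/3)^{l/4}\int_ZN^{1/2}.$$
It remains to see that the integral is finite. Let $d$ be the degree of $F$. On a great circle where $F\not\equiv0$ we have $|F'/F|\le d+\sum_j|e^{i\psi}-\zeta_j|^{-1}$ for at most $2d$ complex numbers $\zeta_j$. So $\int|F'/F|^{1/2}d\psi$ is bounded in terms of $d$ alone. Averaging over great circles bounds the integral of $N^{1/2}$ over each tangent sphere by one constant. As $M$ has finite volume, $N=0$.
\end{proof}

Fix $p\in M$ at which $F$ does not vanish identically. Let $B$ be the quotient by $V$ of the fiber of $Z$ over $p$. It is an $m$-manifold of oriented planes in $T_pM$, with tangent space $L$. The map
$$\zeta:B\to\mathbb P(T_pM\otimes\C),\qquad\zeta=[v+ie],$$
is an injective immersion with differential $f\mapsto f+iCf$. Let $\mathcal H$ be the pullback of the hyperplane bundle.

\subsection{Excluding $G_2$}

\begin{prop}\label{g2}
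The case $l=3$ does not occur.
\end{prop}

\begin{proof}
Suppose $l=3$. By (\ref{rho}), $\ker(T^2+1)$ is the part of $W$ on which the infinitesimal rotation has eigenvalues $\pm\frac32i$. The eigenspaces in $\fg$ for $0$ and $\pm\frac32i$ form a subalgebra containing $\fh$. So $\R V\oplus\ker(T^2+1)$ is integrable on an open set, and hence on $Z$. Intersecting with the fiber shows that the plane field $\ker(C^2+1)$ on $B$, whose complexification is $\ell\oplus\bar\ell$, is integrable. Let $\Gamma$ be an integral leaf. It is mapped by $\zeta$ to a complex curve, with $T^{1,0}\Gamma=\bar\ell$. By Lemma \ref{mean} it lies in a level set of $F$, which is a compact subset of $B$.

We claim that $\Gamma$ is compact. Let $z(\tau)\in\C^6$ be a local holomorphic lift of $\zeta|_\Gamma$, and put $w=\overline{z(0)}$. The bivector $\Pi(z(\tau)+\overline{z(\tau')})$ is proportional to $z(\tau)\wedge\overline{z(\tau')}$ when $\tau=\tau'$, and so for all $\tau,\tau'$. Thus the algebraic set $\{y:\Pi(y)\wedge w=0\}$ contains the three dimensional cone swept out by the planes $z(\tau)\wedge w$. Near $z(0)+w$ this set is a fiber of the holomorphic extension of $v\mapsto[v-ie]$, whose rank there is that of $1-iC$, namely three. So the set has dimension three near that point, and the cone is an open piece of an algebraic threefold. The line of $z(\tau)$ is the second null line in the plane $y\wedge w$ and depends rationally on $y$. Hence $\zeta(\Gamma)$ lies in an algebraic curve and $\Gamma$ has finite area. A leaf contained in a compact set is complete, and its unit discs have area bounded below. This proves the claim.

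Let $g$ be the genus of $\Gamma$ and $\delta\ge1$ the degree of $\mathcal H$ on it. Let $L^-\subset L_\C$ and $\F^-\subset\F_\C$ be the generalized eigenspaces of $C$ for $-i$. They are rank two bundles on $B$, on which $C$ has a single Jordan block. The map $1+iC$ is an isomorphism $L^-\to\F^-\otimes\mathcal H$. The map $1-iC:L^-\to\F^-\otimes\mathcal H^{-1}$ has kernel $\bar\ell$, and its image is the eigenline. The normal bundle of $\Gamma$ is therefore
$$L^-/\bar\ell\ \cong\ T\Gamma\otimes\mathcal H^{-2}.$$
Being the normal bundle of a leaf, it is flat. Milnor's inequality for flat oriented plane bundles \cite{mi} gives $|2-2g-2\delta|\le\max(g-1,0)$, so $g=0$ and $\delta=1$. Then $\deg L^-=2$ and $\deg\F^-=0$. As a real bundle on $\Gamma$, the trivial bundle $T_pM$ is isomorphic to $\mathcal H^{-1}\oplus\F^-$, whose second Stiefel--Whitney class is non-zero. This is a contradiction.
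\end{proof}

\subsection{The complex structure}

\begin{thm}\label{k1}
If $k=1$, then $M$ is complex hyperbolic.
\end{thm}

\begin{proof}
By Proposition \ref{g2} we have $l=1$, so $T^2=-1$ and $L_\C=\ell\oplus\bar\ell$. By Lemmas \ref{circle} and \ref{mean}, $F$ is a positive constant on $S_pM$. Hence $e$ can be chosen smoothly on the whole sphere, and $V$ generates a free circle action there. Replace $B$ by the corresponding component.

Since $C^2=-1$, the image of $d\zeta$ is a complex subspace, so $\zeta(B)$ is a compact complex submanifold of dimension $m/2$. The unit circle bundle of $\mathcal H^{-1}$ is the sphere $S_pM$. By the Gysin sequence $c_1(\mathcal H)^{m/2}$ generates the top cohomology of $B$. Thus $\zeta(B)$ has degree one and is the projectivization of an isotropic subspace of dimension $n/2$. In other words, $e=Iv$ for an orthogonal complex structure $I$ on $T_pM$.

The same holds at nearby points, so $I$ is a local almost Hermitian structure. As $e$ is parallel along geodesics, $(\n_vI)v=0$. Hence $(\n_yI)v=Ay$, where $A=-\n_vI$ is skew, anticommutes with $I$, and annihilates $v$ and $e$. For $\xi\in W$ we have $\xi_2=A\xi_0+I\xi_1$, and (\ref{net}) gives
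$$T(\xi_0,\xi_1)=(-I\xi_0,\ 2A\xi_0+I\xi_1),\qquad(T^2+1)(\xi_0,\xi_1)=(0,\ 4IA\xi_0).$$
So $A=0$. The metric is therefore K\"ahler near $p$, with constant holomorphic sectional curvature $-1$. By analyticity $\n R=0$ on $M$, and the theorem follows.
\end{proof}

The theorems of the introduction now follow.

\begin{proof}[Proof of Theorem \ref{mainJ}]
Rescale the metric as in Proposition \ref{reduce}. If $m=0$, then $M$ is real hyperbolic. Otherwise $M$ is locally symmetric and negatively curved by Theorem \ref{k2} or Theorem \ref{k1}. The spaces listed in the statement are the simply-connected symmetric spaces of negative curvature.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainP}]
Let $E$ be the unit normal to a geodesic within a totally geodesic surface of curvature $-1$. Then $e^tE$ is a Jacobi field as in (J), so Theorem \ref{mainJ} applies.
\end{proof}

In \cite{co,li} one asks only for a parallel normal field $E$ along each geodesic with $\sec(\dot\gamma,E)\equiv-1$. When $-1$ is not extremal, $E$ need not be an eigenvector of the Jacobi operator, and equation (\ref{vert}) is unavailable. Our argument does not decide whether this weaker condition forces a finite volume manifold of dimension at least four to be locally symmetric.

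\end{document}
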